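\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{teosn}{Theorem}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Stable saddles and stable valleys]{On the Lagrange\,-\,Dirichlet converse in the smooth class: stable saddles and stable valleys}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 2$ we construct a smooth potential whose only critical point is a topological saddle and is Lyapunov stable. In the plane, the potential can be taken real analytic away from the equilibrium and stable for every kinetic term, and every topological type of isolated critical point other than the maximum occurs. We also prove that a smooth simple closed plane curve is the set of global minimums of a smooth potential, all of them Lyapunov stable, if and only if it contains no straight segment.
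\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study how far the shape of a potential determines the stability of an equilibrium. Let us first fix the terminology. \textit{Smooth} means $C^\infty$. A \textit{mechanical system} on a manifold $M$ consists of a smooth Riemannian metric $g$, the \textit{kinetic term}, and a smooth function $U$, the \textit{potential}. Its \textit{motions} are the solutions of the Euler-Lagrange equations of
$$L(x,v)=\tfrac12\,g_x(v,v)-U(x),\qquad (x,v)\in TM.$$
The energy $h=\frac12 g(\dot x,\dot x)+U(x)$ is constant along a motion, which therefore stays in the \textit{Hill region} $[U\leq h]$. The system is \textit{Newtonian} if $g$ is Euclidean, so that $\ddot x=-\nabla U(x)$. A critical point $p$ of $U$ is \textit{Lyapunov stable} if the motions whose initial state is close enough to $(p,{\bf 0})$ remain, for all future time, in any prescribed neighbourhood of $(p,{\bf 0})$.

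Two classical results decide stability from the shape of the potential alone. The first is proved in \cite{Di} and the second in \cite{Ha}.

\begin{teosn}[J. L. Lagrange, L. G. Dirichlet]
If $U$ has a strict local minimum at $p$, then $p$ is Lyapunov stable.
\end{teosn}

\begin{teosn}[P. Hagedorn]
If $U$ has a strict local maximum at $p$, then $p$ is Lyapunov unstable.
\end{teosn}

Both hypotheses are invariant under \textit{topological equivalence}, that is, under composition of the potential with a local homeomorphism. Between them lie the saddles and the non strict minimums. A. M. Lyapunov \cite{Ly} asked whether these are always unstable.

Some hypothesis is needed. In the example of P. Painlev\'e and A. Wintner \cite{Wi}, $U(x)=\exp(-x^{-2})\cos(x^{-1})$, the origin is stable because infinitely many potential barriers accumulate at it. M. Laloy \cite{La} obtained a stable planar example without such barriers by combining two potentials of this kind in separate variables. These examples rely on oscillation. The equilibrium is a limit of other critical points, and the potential is not topologically equivalent to any analytic function.

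There are two natural ways of ruling this out: to assume that the critical point is isolated, or to assume that the potential is real analytic. Problem 1971-4 of V. I. Arnold \cite{Ar} makes both assumptions, and asks for the instability of a critical point of a Newtonian system which is not a minimum. In dimension two it was solved by V. P. Palamodov \cite{Pa1} and S. D. Taliaferro \cite{Ta}; see also \cite{Ko} and \cite{Br}. In arbitrary dimension a solution was announced in \cite{Pa2}, with a proof described as incomplete in \cite{BP}. The following result appears in the recent preprint \cite{Yu}.

\begin{teosn}[X. Yuan]
In a Newtonian system with a real analytic potential, a critical point which is not a local minimum is the limit of a non constant motion. In particular it is Lyapunov unstable.
\end{teosn}

Thus, given analyticity, isolation is superfluous. For non strict minimums of analytic potentials, instability was proved in dimension two by M. Laloy and K. Peiffer \cite{LP}. The starting point of the present work is the following theorem of \cite{BP}.

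\begin{teosn}[J. M. Burgos, M. Paternain]
For a real analytic potential in dimension three, the Lyapunov unstable points contain an open and dense subset of the set of non strict local minimums.
\end{teosn}

The dynamical part of its proof is a criterion valid for smooth potentials $U\geq 0$: a zero of $U$ is unstable if near it there is a Lipschitz vector field $X$, non null at the point, with $|X(U)|\leq CU$. Analyticity serves to construct $X$. In the same direction, it is proved in \cite{BMP} that a hypersurface of minimums is unstable if $U$ is a function of a regular equation of the hypersurface, however flat this function may be.

All this suggests that analyticity is only needed to tame the shape of the potential. One would then expect instability at an isolated saddle of a smooth potential, where the particle can run downhill, and along a smooth curve of minimums, where it can run along the level floor of a valley. We prove that both expectations are false.

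\begin{teo}\label{main}
Let $n\geq 2$ and let $q$ be a non degenerate indefinite quadratic form on $\R^n$. There is a homeomorphism $\Phi$ of $\R^n$ fixing the origin such that $U=q\circ\Phi$ is smooth, the origin is its only critical point, and the origin is a Lyapunov stable equilibrium of $\ddot x=-\nabla U(x)$.
\end{teo}

Hence the smooth version of Arnold's problem has a negative answer in every dimension $n\geq2$. We know of no earlier example of a stable isolated critical point which is not a minimum. In the plane more is true: it is enough to lose analyticity at one point, and the kinetic term plays no role.

\begin{teo}\label{plane}
For every $k\geq 1$ there is a homeomorphism $\Phi$ of $\C=\R^2$, restricting to a real analytic diffeomorphism of $\C-\{0\}$, such that $U=\re(\Phi^k)$ is smooth and the origin is a Lyapunov stable equilibrium for every smooth kinetic term.
\end{teo}

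This determines which isolated critical points in dimension two are unstable because of their shape. They are exactly those of Hagedorn's theorem.

\begin{cor}\label{classification}
An isolated critical point of a smooth function on a surface is topologically equivalent to a Lyapunov stable isolated critical point of a smooth potential if and only if it is not a local maximum.
\end{cor}

For a curve of minimums there is an obvious obstruction to stability. If the curve contains a straight segment, uniform motion along the segment solves Newton's equation, so the interior points of the segment are unstable. There is no other obstruction.

\begin{teo}\label{valley}
Let $Z\subset\R^2$ be a smooth simple closed curve containing no straight segment. There is a smooth potential $U\geq 0$ on $\R^2$ with zero locus $Z$ such that:
\begin{enumerate}
\item The supremum of the diameters of the Newtonian motions of energy at most $h$ tends to zero as $h\to0$. In particular, every point of $Z$ is Lyapunov stable.
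\item Near $Z$ we have $U=\dist(\cdot,Z)^2\circ\Phi$, where $\Phi$ is a homeomorphism between neighbourhoods of $Z$ which fixes $Z$ pointwise and is a diffeomorphism off $Z$. In particular, $U$ has no other critical points near $Z$.
\end{enumerate}
\end{teo}

Taking for $Z$ a circle and adding the square of a third coordinate, we get a smooth potential on a solid torus whose local minimums form a circle and are all stable. So the theorem of Burgos and Paternain fails completely in the smooth class, even when the set of minimums is an analytic curve. Moreover, every point of $Z$ is unstable for a kinetic term which makes $Z$ a geodesic. The dependence of stability on the kinetic term, discovered by M. L. Bertotti and S. V. Bolotin \cite{BB}, therefore occurs at minimums.

The proofs use what we call \textit{gates}: regions which the Hill region crosses but no motion does. They are constructed in section \ref{gates}. The first gate has no critical points, and section \ref{saddles} inserts it infinitely many times in each descending sector of a saddle. The second is crossed by a curve of minimums. It is obtained by cutting a very thin canyon in a separable potential. This perturbation is not small, even in the $C^0$ norm, but the curvature of the canyon makes its effect on a return map small in a high $C^\nu$ norm. Section \ref{valleys} distributes these gates along $Z$, at all small energies.

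Several of the ideas have antecedents. That a conserved quantity of an integrable piece can separate the parts of a connected region is the principle of the Penrose unilluminable room \cite{PP} and of the Bunimovich mushroom \cite{Bun}. Confinement by invariant curves is due to Arnold and Moser. Repeating a block at shrinking scales with rapidly decreasing amplitudes is the usual way of building smooth counterexamples; see \cite{KT}, \cite{Ur} and the recent stable isolated zero of a smooth magnetic field of A. Enciso and D. Peralta-Salas \cite{EP}.

We do not know whether Corollary \ref{classification} holds in dimension $n\geq3$, nor whether a saddle in such a dimension can be stable for every kinetic term.

\section{Gates}\label{gates}

\subsection{Preliminaries on twist maps}

Let $\T=\R/\Z$. We use the small twist theorem of \cite{Mo}; see also \cite{Or}. It is important that its constants do not depend on $\omega$ or $\delta$.

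\begin{teo}[J. Moser]\label{twist}
There are an integer $\nu\geq1$ and $\varepsilon_0>0$ with the following property. Let $\omega\in\R$, $0<|\delta|\leq1$, and let $P:\T\times[-1,1]\to\T\times\R$ be a smooth embedding of the form
$$P(\vartheta,I)=\big(\vartheta+\omega+\delta\,(I+f_1(\vartheta,I)),\ I+\delta f_2(\vartheta,I)\big),\qquad \|f_1\|_{C^\nu}+\|f_2\|_{C^\nu}\leq\varepsilon_0 .$$
Suppose that every non contractible simple closed curve meets its image. Then each of the annuli $1/4<\pm I<3/4$ contains a non contractible invariant simple closed curve.
\end{teo}

The region between the two curves is invariant. Hence \textbf{an orbit starting in $|I|\leq1/4$ stays forever in $|I|\leq3/4$.}

We apply the theorem to return maps of mechanical systems on annular sections of an energy level. For these the intersection hypothesis is automatic. Indeed, such a map preserves the action $\oint p\,dq$ of closed curves, whereas two disjoint non contractible simple curves with the same orientation have different actions, because $dp\wedge dq$ is an area form on the section.

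Throughout the paper $m=\nu+3$, and time is denoted by $\tau$.

\subsection{Definition and statement of the theorems}\label{statements}

\begin{defi}
Consider a compact plane region with two marked boundary arcs, its doors. A mechanical system on the region is a gate at energy $h$ if no motion of energy $h$ contained in the region joins the two doors.
\end{defi}

By time reversibility, the order of the doors is irrelevant.

For the first gate, take polar coordinates on $\Omega=\{r>0,\ |\theta|<\pi\}$ and define
\begin{equation}\label{polar}
W=\frac12\left(r^2+\frac{\theta^2}{r^2}\right)-1,\qquad D=\left\{\tfrac18\leq r\leq2,\ -2\leq\theta\leq\tfrac34\right\}.
\end{equation}
The doors are $D_1=D\cap[\theta=3/4]$ and $D_2=D\cap[r=1/8]$. Note that $W$ has no critical points and that the Hill region $[W\leq0]$ joins the doors.

\begin{teo}\label{polar_gate}
Every mechanical system on $D$ whose kinetic term and potential are close enough in $C^m(D)$ to the Euclidean metric and to $W$ is a gate at energy zero.
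\end{teo}

For the second gate, take a smooth even convex function $u:\R\to[0,\infty)$ with zero locus $[-1,1]$. Let $T(e)$ be the period of $\ddot x=-u'(x)$ at energy $e>0$. Since $T(e)\geq4/\sqrt{2e}$, there are arbitrarily small $e$ with $T'(e)\neq0$. Replacing $u$ by $u/(2e)$ for such an $e$, we may assume that
$$T'(1/2)\neq0,\qquad u(5/4)\geq2 .$$
Fix $\lambda\in(1/2,1)$ such that $T'(h/2)\neq0$ for every $h\in[\lambda,1]$, and define
$$V_0(x,y)=u(x)+u(y),\qquad Q=[-5/4,5/4]^2 .$$
The doors of $Q$ are its right side and its top side. Since $V_0\geq2$ on $\partial Q$, we open them by cutting a canyon along a slightly curved arc. Put $R=100$ and $S=5\exp(12R)+1$. These values only matter in section \ref{valleys}.

\begin{defi}
An $\alpha$-arc is a smooth unit speed curve $\gamma:[-S,S]\to\R^2$ with $\gamma(0)=(1/2,1/2)$ and $\gamma'(0)=(1,-1)/\sqrt2$, whose signed curvature satisfies $\alpha\leq\kappa\leq2\alpha$ and $\|\kappa\|_{C^m}\leq1$.
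\end{defi}

Let ${\bf n}$ be $\gamma'$ rotated by $\pi/2$. For small $\alpha$, the map $(s,t)\mapsto\gamma(s)+t\,{\bf n}(s)$ defines \textit{normal coordinates} on the box $B=\{|s|\leq S,\ |t|\leq3R\}$. They are $O(\alpha)$-close in the $C^1$ norm to
\begin{equation}\label{rigid}
s=(x-y)/\sqrt2,\qquad t=(x+y-1)/\sqrt2 .
\end{equation}
In particular $Q\subset\{|s|<4,\ |t|<4\}$. Fix a smooth even function $\chi$ with $\chi=0$ on $[0,1]$, $\chi'>0$ on $(1,2)$ and $\chi=1$ on $[2,\infty)$.

\begin{teo}\label{square_gate}
There are a positive integer $N$ and $\alpha_0>0$ with the following property. Consider an $\alpha$-arc with $0<\alpha<\alpha_0$, a width $0<w\leq\alpha^N$ and a smooth function $E$ with $\|E\|_{C^m(Q)}\leq\alpha^N$. Then the Newtonian system on $Q$ with potential
$$V=\chi(t/w)\,V_0+E$$
is a gate at every energy $h\in[\lambda,1]$.
\end{teo}

The polynomial dependence on $\alpha$ is what will make the potential of Theorem \ref{valley} smooth.

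\subsection{Proof of Theorem \ref{polar_gate}}

The Hamiltonian of the unperturbed system is
$$H_0=\frac12\left(p_r^2+r^2+\frac{\Lambda^2}{r^2}\right)-1,\qquad \Lambda=\sqrt{p_\theta^2+\theta^2},$$
and $\Lambda$ is a first integral. Consider the states with $H_0=0$ and $1/3\leq\Lambda\leq2/3$. They satisfy $|\theta|\leq2/3$ and $1/18\leq r^2\leq2$, so they form a compact invariant set lying over the interior of $D$. On this set $(r^2)\,\ddot{}=4-4r^2$ and, measuring time from a minimum of $r$,
$$r^2=1-\sqrt{1-\Lambda^2}\,\cos2\tau .$$
Write $\theta=\Lambda\sin2\pi\vartheta$ and $p_\theta=\Lambda\cos2\pi\vartheta$. Then $2\pi\dot\vartheta=r^{-2}$, and $\int_0^\pi r^{-2}d\tau=\pi/\Lambda$. Hence the return map of the transversal section $\{p_r=0,\ r<1\}$ is
$$(\vartheta,\Lambda)\mapsto\left(\vartheta+\frac1{2\Lambda},\ \Lambda\right).$$
Putting $\Lambda=1/2+\eta I$, it takes the form in Theorem \ref{twist} with $\delta=-2\eta$, $f_2=0$ and $\|f_1\|_{C^\nu}=O(\eta)$. Fix $0<\eta<1/12$ such that $\|f_1\|_{C^\nu}\leq\varepsilon_0/2$.

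Now perturb the system slightly in $C^m(D)$. The same equations define a section of the new zero energy level, with the same coordinates $(\vartheta,I)$, and the return map changes slightly in $C^\nu$. So Theorem \ref{twist} applies to it. A zero energy motion through a state with $\Lambda=1/2$ reaches the section in bounded time, at a point with $|I|\leq1/4$. All its later returns have $|I|\leq3/4$, and $\Lambda$ varies little between returns. Thus $\Lambda>1/3$ for all future time.

On the other hand, $H_0\leq1$ on the perturbed energy level, so $|\theta|\leq\Lambda\leq2r$ there. A motion from $D_1$ to $D_2$ would go from $\Lambda\geq3/4$ to $\Lambda\leq1/4$, which is impossible. \qed

\subsection{Proof of Theorem \ref{square_gate}}

In this subsection, the exponent $K$ and the implicit constants are independent of $N$, $\alpha$, the arc, $w$, $E$ and $h$. The value of $K$ will be increased finitely many times. \textbf{A quantity is moderate if it is $O(\alpha^{-K})$ and negligible if it is $O(\alpha^{N-K})$.} We take $N$ large with respect to all the exponents which occur, and then $\alpha_0$ small.

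The system with potential $V_0$ has the first integrals
$$H_0=\tfrac12(\dot x^2+\dot y^2)+u(x)+u(y),\qquad G=\tfrac12(\dot x^2-\dot y^2)+u(x)-u(y).$$
By \eqref{rigid}, both $x$ and $y$ are greater than $-1/3$ on the \textit{strip} $Q\cap[\,|t|\leq2w\,]$. Hence $V=V_0+E$ outside the two disjoint \textit{canyons}
$$C_1=Q\cap[\,|t|\leq2w,\ x\geq1\,],\qquad C_2=Q\cap[\,|t|\leq2w,\ y\geq1\,].$$
A state is \textit{free} if its position is not in the interior of $C_1\cup C_2$ relative to $Q$. A free state of energy $h$ has $H_0=h-E\in[1/2,3/2]$, so its distance to $\partial Q$ is bounded from below. All the motions we consider have speed at most $2$.

The symmetry $(x,y,s)\mapsto(y,x,-s)$ preserves the class of $\alpha$-arcs, exchanges the canyons and changes the sign of $G$. The next two lemmas therefore have mirror versions, which we use without further comment. Put $c=1/30$.

\begin{lema}[Transversality]\label{transversality}
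If a state over $Q$ satisfies $x\geq3/4$, $|t|\leq1/10$, $H_0\geq1/2$ and $G\leq c\alpha$, then $|\dot t|\geq c\alpha$.
\end{lema}
\begin{proof}
By \eqref{rigid} we have $1/5\leq s\leq2$ and $|y|<1$. Hence $u(y)=0$, and
$$\dot y^2=H_0-G\geq1/4,\qquad \dot x^2\leq\dot y^2+2G\leq(|\dot y|+2c\alpha)^2 .$$
The normal ${\bf n}(s)$ makes an angle $\pi/4+\omega$ with the $x$-axis, where $\omega=\int_0^s\kappa\in[\alpha/5,4\alpha]$. Therefore
\begin{align*}
|\dot t|&\geq\sin(\pi/4+\omega)\,|\dot y|-\cos(\pi/4+\omega)\,|\dot x|\\
&\geq\sqrt2\,|\dot y|\sin\omega-2c\alpha\ \geq\ \alpha/8-2c\alpha\ \geq\ c\alpha .\qedhere
\end{align*}
\end{proof}

\begin{lema}[Crossing]\label{crossing}
Consider a free state of energy $h$ with $x\geq7/8$, $|t|\leq2w$ and $G\leq c\alpha$.
\begin{enumerate}
\item The state belongs to a piece of motion of $V$, interior to $Q$, which crosses the strip transversally from one edge to the other in negligible time. The free states of this piece differ negligibly from each other.
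\item Write the transition map between the two edges in the coordinates $(s,p_s)$. Within distance $\alpha^3/2$ of the given value of $(s,p_s)$, it differs from the identity negligibly in $C^\nu$.
\end{enumerate}
The same holds for the potential $V_0$ in place of $V$.
\end{lema}
\begin{proof}
In normal coordinates the metric is $(1-\kappa t)^2ds^2+dt^2$, so $p_t=\dot t$ and the energy level is
$$p_t^2=\Delta(s,p_s,t),\qquad \Delta=2(h-V)-\frac{p_s^2}{(1-\kappa t)^2}.$$
Let $\Delta_0$ be the same expression with $V_0+E$ in place of $V$. Since $0\leq\chi\leq1$ and $V_0\geq0$, we have $\Delta\geq\Delta_0$, with equality at free states. The Lipschitz constant of $\Delta_0$ is bounded, and $\Delta_0\geq c^2\alpha^2$ at the given state by Lemma \ref{transversality}. Hence
$$\Delta\geq\Delta_0\geq c^2\alpha^2/2$$
whenever $|t|\leq2w$ and $(s,p_s)$ is within $\alpha^3$ of its given value. In this region $p_t=\pm\sqrt\Delta$, and taking $t$ as the independent variable we have
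$$\frac{ds}{dt}=\mp\,\partial_{p_s}\sqrt\Delta,\qquad \frac{dp_s}{dt}=\pm\,\partial_s\sqrt\Delta .$$
The right hand sides, and their derivatives with respect to $(s,p_s)$ up to order $\nu+1$, are moderate, \textbf{because the factor $\chi(t/w)$ is never differentiated.} The interval of integration has length $4w\leq4\alpha^N$. By Gronwall's inequality, applied to these equations and to their variational equations, the solutions starting within $\alpha^3/2$ of the given value stay in the region, and the flow differs from the identity negligibly in $C^\nu$.

The elapsed time is $O(w/\alpha)$, so the piece stays away from $\partial Q$. At its free states $p_t=\pm\sqrt{\Delta_0}$, so these values of $p_t$ also differ negligibly. For $V_0$, take $\chi=1$ and $E=0$ in the same argument.
\end{proof}

Fix a constant $T_0$ greater than $T(e)$ for every $e\in[1/8,1]$.

\begin{lema}\label{shadowing}
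Consider a motion of $V$ of energy $h$ starting at a free state with $|G|\leq c\alpha/2$. It stays in $Q$ for $0\leq\tau\leq T_0$. During this time its free states differ negligibly from the simultaneous states of the motion of $V_0$ with the same initial condition. In particular $G$ varies negligibly on them.
\end{lema}
\begin{proof}
We argue as long as $|G|\leq c\alpha$ at the free states. The motion can enter a canyon only at a free state. By Lemma \ref{crossing}, each visit to a canyon is then part of a crossing of the strip, which takes a negligible time and changes the state negligibly. By Lemma \ref{transversality}, $|t|$ keeps increasing for a time $1/30$ after such a crossing. So the number of these crossings before time $T_0$ is bounded. Between them the motion is a motion of $V_0+E$, and Gronwall's inequality gives the stated estimate. The estimate in turn keeps $|G|$ below $2c\alpha/3$ at the free states and keeps the motion away from $\partial Q$, so the argument applies up to time $T_0$.
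\end{proof}

Consider the section $\Sigma=\{x=-3/4,\ \dot x>0\}$ of the energy level $h$. It is far from the strip. Let $\vartheta\in\T$ be the phase of the $y$-oscillator, that is, the time elapsed along its orbit since $y=0$, $\dot y>0$, divided by the period. Let
$$\xi=h-\dot y^2-2u(y).$$
We use $(\vartheta,\xi)$ as coordinates on $\Sigma$, both for $V$ and for $V_0$. We have $G=\xi-E$ in the first case and $G=\xi$ in the second. The return map of $V_0$ is
\begin{equation}\label{P0}
P_0(\vartheta,\xi)=\left(\vartheta+\frac{T((h+\xi)/2)}{T((h-\xi)/2)},\ \xi\right).
\end{equation}
By Lemma \ref{shadowing}, the return map $P$ of $V$ is defined on the annulus $|\xi|\leq c\alpha/3$.

\begin{lema}\label{return}
On this annulus, $P-P_0$ is negligible in $C^\nu$.
\end{lema}
\begin{proof}
Fix a point of the annulus, and call \textit{reference motion} the motion of $V_0$ from this point to its first return. A \textit{passage} is an instant at which it has $t=0$ and $\max(x,y)\geq9/10$. The \textit{window} of a passage is the time interval of radius $1/30$ around it. By Lemma \ref{transversality}, $|\dot t|\geq c\alpha$ throughout each window. Hence the number of passages is bounded.

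Suppose that at some instant the reference motion is within $\alpha^2$ of a canyon. Then $|t|\leq2\alpha^2$ and $\max(x,y)\geq1-\alpha^2$, so by the same lemma there is a passage within a time $O(\alpha)$. Thus, outside the windows, the reference motion is at distance at least $\alpha^2$ from the canyons.

Cut the reference motion at the two instants around each passage at which $|t|=2w$. Near the chosen point, this writes $P_0$ as a composition of a bounded number of maps of two kinds.

The maps of the first kind are the transitions across the strip. By Lemma \ref{crossing}, they differ from the identity negligibly in $C^\nu$, both for $V_0$ and for $V$.

The maps of the second kind follow the flow of $V_0$, for a bounded time, between two of the sections $\Sigma$ and $[t=\pm2w]$. These sections are met with transversal velocity at least $c\alpha$. By the implicit function theorem, such a map is defined on a ball of radius $\alpha^K$, has moderate $C^{\nu+1}$ norm there, and changes negligibly in $C^\nu$ when $V_0$ is replaced by $V_0+E$. Increasing $K$, we may assume that the corresponding pieces of motion of $V_0+E$ stay within $\alpha^3$ of the reference motion. They consist of free states. Indeed, in the windows $t$ is monotone, so they lie outside the open strip, and outside the windows they are at positive distance from the canyons. Hence they are also motions of $V$.

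So $P$ is the composition of the perturbed maps in the same order, and the chain rule gives the estimate at the chosen point. The constants do not depend on that point.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{square_gate}]
Put $\xi=c\alpha I/3$. By \eqref{P0} and Lemma \ref{return}, $P$ has the form in Theorem \ref{twist} with
$$\delta=\frac{c\alpha}{3}\,\frac{T'(h/2)}{T(h/2)},\qquad \|f_1\|_{C^\nu}+\|f_2\|_{C^\nu}=O(\alpha)+O(\alpha^{N-K}).$$
The theorem applies. Together with Lemma \ref{shadowing}, it gives the following.

\medskip
\noindent\textbf{Confinement:} \textit{If a motion has a free state with $|G|\leq\alpha^2$, then $|G|\leq c\alpha/2$ at all its later free states.}
\medskip

Suppose that a motion in $Q$ of energy $h$ goes from the right side to the top side. Since $V_0\geq2$ on $\partial Q$, it starts in the relative interior of $C_1$ and ends in that of $C_2$. Let $\tau_1$ and $\tau_2$ be the first and the last instants at which it is free.

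At time $\tau_1$ the motion is in $C_1$. If $G(\tau_1)\leq c\alpha$, then by Lemma \ref{crossing} this instant belongs to a crossing interior to $Q$. Just before the crossing the motion is outside the strip, hence free, against the choice of $\tau_1$. So $G(\tau_1)>c\alpha$. Symmetrically, $G(\tau_2)<-c\alpha$.

Let $\tau_*$ be the first free instant with $G(\tau_*)\leq0$. If it is a limit of earlier free instants, then $G(\tau_*)=0$. Otherwise there is a last free instant $\tau'<\tau_*$. The motion lies in a single canyon during $[\tau',\tau_*]$, and $G(\tau')>0\geq G(\tau_*)$. If the canyon is $C_1$ we apply Lemma \ref{crossing} at $\tau_*$, and if it is $C_2$ we apply its mirror version at $\tau'$. In both cases $[\tau',\tau_*]$ is part of one crossing, so $G(\tau')-G(\tau_*)$ is negligible.

In all cases $|G(\tau_*)|\leq\alpha^2$. By confinement $|G(\tau_2)|\leq c\alpha/2$, a contradiction.
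\end{proof}

\section{Proof of Theorems \ref{main} and \ref{plane}}\label{saddles}

\subsection{A barrier in an annulus}

We first show that the potential $W$ of \eqref{polar} is a coordinate, and that in the resulting chart the gate $D$ separates a point from infinity. Let $\Pi=\{\zeta\in\C\ |\ \re\zeta\leq1/2\}$.

\begin{lema}\label{separation}
There are a smooth open embedding $\Gamma:\Omega\to\C$ with $\re\Gamma=W$ and numbers $0<a<b$ such that:
\begin{enumerate}
\item $\Gamma(D)$ is contained in the slit annulus $\{a<|\zeta|<b\}-[0,\infty)$.
\item Every path in $\Pi$ from $|\zeta|=a$ to $|\zeta|=b$ has a subpath in $\Gamma(D)$ joining $\Gamma(D_1)$ to $\Gamma(D_2)$.
\end{enumerate}
\end{lema}
\begin{proof}
The map $(r,\theta)\mapsto r+i\theta/r$ embeds $\Omega$ in the right half plane. Its modulus is $\sqrt{2W+2}$ and its argument is $\arctan(\theta/r^2)$. Hence
$$\Gamma=W+i\left(\arctan(\theta/r^2)-\pi/4\right)$$
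is an open embedding. It vanishes at $r=\theta=1$, and it takes values in $[0,\infty)$ only where $\theta=r^2\geq1$. No such point lies in $D$.

On $[W\leq1/2]$ we have $|\theta|\leq3/2$ and $|\theta|/\sqrt3\leq r\leq\sqrt3$. Therefore the sets
$$K_1=[W\leq1/2,\ \theta\geq3/4],\qquad K_2=[W\leq1/2,\ r\geq1/8]$$
are compact, $K_1\subset K_2-D_2$ and $K_2-K_1\subset D$. Relative to $\Pi$, the boundary of $\Gamma(K_i)$ is contained in $\Gamma(D_i)$, and $\Gamma(K_1)$ is a neighbourhood of $0$. Choose $a$ small and $b$ large so that the first item holds, $[\,|\zeta|\leq a\,]\subset\Gamma(K_1)$ and $\Gamma(K_2)\subset[\,|\zeta|<b\,]$.

Given a path as in the second item, stop it at its first point on the relative boundary of $\Gamma(K_2)$, and start it at the last preceding point in $\Gamma(K_1)$.
\end{proof}

Fix $k\geq1$, and let $f(z)=\re(z^k)$ and $A=\{a\leq|z|^k\leq b\}$. The rays on which $z^k\in[0,\infty)$ cut the interior of $A$ into $k$ open sectors $O_1,\ldots,O_k$. We say that a motion \textit{crosses} an annulus if a piece of it, contained in the annulus, joins the two boundary circles.

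We will use the disc theorem (\cite{Hi}, Chapter 8, Section 3): two smooth embeddings of a closed disc in a connected oriented surface without boundary, with the same orientation, differ by a compactly supported diffeomorphism of the surface.

\begin{prop}\label{barrier}
For every constant metric $g$ on the plane there are $\varepsilon_g>0$ and a diffeomorphism $\phi_g$ of the plane, with compact support in $O_1\cup\ldots\cup O_k$, with the following property. If the kinetic term and the potential of a system are $\varepsilon_g$-close in $C^m(A)$ to $g$ and to $f\circ\phi_g$, then no motion of energy zero crosses $A$.
\end{prop}
\begin{proof}
The map $z\mapsto z^k$ is a diffeomorphism from each $O_i$ onto the slit annulus. Hence there is an embedding $\Gamma_i:D\to O_i$ with $\Gamma_i^k=\Gamma$. Let $\iota_i:D\to O_i$ be an affine embedding, with the same orientation as $\Gamma_i$, such that $\iota_i^*g$ is a constant multiple of the Euclidean metric. Both embeddings extend to a smooth closed disc slightly larger than $D$. By the disc theorem there is $\phi_g$, supported as required, with $\phi_g\circ\iota_i=\Gamma_i$ for every $i$. Then
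$$f\circ\phi_g\circ\iota_i=W\qquad\mbox{on }D .$$
Multiplying a kinetic term by a constant only rescales time. So by Theorem \ref{polar_gate} there is $0<\varepsilon_g<1/2$ such that the systems in the statement are gates at energy zero on every $\iota_i(D)$.

Suppose that a zero energy motion $z(\tau)$ crosses $A$. Along the crossing $f\circ\phi_g\leq\varepsilon_g$, so $\phi_g(z(\tau))^k$ is a path in $\Pi$ joining $|\zeta|=a$ and $|\zeta|=b$. By Lemma \ref{separation}, a piece of the motion lies in the disjoint union of the sets $\iota_i(D)$, hence in one of them, and joins its doors. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{plane} and Corollary \ref{classification}}

The balls of center $g$ and radius $\varepsilon_g/2$ cover the space of constant metrics. Extract a countable subcover and repeat each of its members infinitely many times. This gives a sequence $(g_j)_{j\geq1}$ such that \textbf{every constant metric is within $\varepsilon_{g_j}/2$ of $g_j$ for infinitely many $j$.}

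Take $0<\varrho<(a/b)^{1/k}$, so that the annuli $A_j=\varrho^jA$ are disjoint. Define $\phi(z)=\varrho^j\phi_{g_j}(z/\varrho^j)$ on $A_j$, and $\phi(z)=z$ elsewhere. This is a homeomorphism of the plane and a diffeomorphism off the origin.

Let $\beta_j:[0,\infty)\to[0,1]$ be smooth and non decreasing, with $\beta_j(|z|)=0$ on $A_{j+1}$ and $\beta_j(|z|)=1$ on $A_j$. Each function $\beta_j(|z|)f(\phi(z))$ is smooth and vanishes near the origin. Choose $0<c_j\leq2^{-j}$ so small that the series
\begin{equation}\label{series}
U_0(z)=\sum_j c_j\,\beta_j(|z|)\,f(\phi(z))
\end{equation}
converges with all its derivatives, uniformly on compact sets. Then $U_0$ is smooth and flat at the origin. The function $\mu=\sum c_j\beta_j$ is smooth, positive and non decreasing on $(0,\infty)$, and $\mu(|z|)$ is a constant $\mu_j$ on $A_j$. In particular $\mu(|\phi(z)|)=\mu(|z|)$, so
$$U_0=f\circ\Phi_0,\qquad \Phi_0=\mu(|\phi|)^{1/k}\,\phi .$$
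The map $\Phi_0$ is a homeomorphism of the plane and a diffeomorphism off the origin. Moreover,
\begin{equation}\label{rescaled}
\frac{U_0(\varrho^jz)}{\mu_j\,\varrho^{jk}}=f(\phi_{g_j}(z)),\qquad z\in A .
\end{equation}

We now make the map analytic. By Whitney's approximation theorem \cite{Wh}, for every positive continuous function $\eta$ on $\C-\{0\}$ there is a real analytic map $\Phi$ on this set such that $|\partial^l(\Phi-\Phi_0)(z)|<\eta(z)$ for every multi-index with $|l|\leq1/\eta(z)$. Diffeomorphisms form an open set in the strong $C^1$ topology (\cite{Hi}, Chapter 2, Section 1). So, if $\eta$ is small enough:
\begin{enumerate}
\item $\Phi$ is a diffeomorphism of $\C-\{0\}$ and $|\Phi-\Phi_0|<|\Phi_0|/2$. Hence $\Phi(0)=0$ extends it to a homeomorphism of $\C$.
\item Writing $U=f\circ\Phi$, all the derivatives of $U-U_0$ tend to zero at the origin. Hence $U$ is smooth and flat there.
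\item For every $j$, the function $U(\varrho^jz)/(\mu_j\varrho^{jk})$ is within $\varepsilon_{g_j}/2$ of $f\circ\phi_{g_j}$ in $C^m(A)$.
\end{enumerate}

Let $g$ be any smooth kinetic term near the origin, regarded as a matrix valued function. If $z(\tau)$ is a motion of $(g,U)$ of energy $h$, then $z/\varrho^j$ is, after a linear change of time, a zero energy motion of the system with kinetic term and potential
$$g(\varrho^j\,\cdot\,),\qquad \frac{U(\varrho^j\,\cdot\,)-h}{\mu_j\,\varrho^{jk}} .$$
The kinetic terms converge to the constant metric $g(0)$ in $C^m(A)$. Choose a ball of our subcover containing $g(0)$, and let $j$ run through the infinitely many indices at which this ball is repeated. For all large such $j$, Proposition \ref{barrier} gives $h_j>0$ such that no motion with $|h|<h_j$ crosses $A_j$.

A motion starting close enough to $(0,{\bf 0})$ therefore stays in the disc bounded by the outer circle of $A_j$. These discs are arbitrarily small, and conservation of energy then keeps the velocity small as well. This proves Theorem \ref{plane}. \qed

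\begin{proof}[Proof of Corollary \ref{classification}]
A local extremum which is an isolated critical point is strict. So the cases of a minimum and a maximum follow from the theorems of Lagrange\,-\,Dirichlet and Hagedorn. Near any other isolated critical point, a smooth function on a surface is topologically equivalent to $\re(z^k)$ plus a constant, for some $k\geq1$ \cite{Pr}. Theorem \ref{plane} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

After a linear change of variables, which we absorb in $\Phi$, we may assume that
$$q=y^2-|x|^2+|v|^2,\qquad (y,x,v)\in\R\times\R^d\times\R^{n-d-1},\quad d\geq1 .$$
It is enough to treat the case $n=d+1$. Indeed, adding $|v|^2$ to the potential adds uncoupled harmonic oscillators, which preserves stability and the uniqueness of the critical point.

Take $k=2$ and $z=y+i\rho$, so that $f=y^2-\rho^2$. Construct $\phi$ as in the previous subsection, with every $g_j$ Euclidean. It preserves the upper half plane and is the identity near every non zero real point. Hence the formula
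$$\hat\phi(y,x)=(y',\ \rho'x/|x|),\qquad y'+i\rho'=\phi(y+i|x|),$$
extended by the identity on $[x=0]$, defines a homeomorphism of $\R^{d+1}$ which is a diffeomorphism off the origin. Choose the $c_j$ so small that \eqref{series} also converges smoothly with $q\circ\hat\phi$ in place of $f\circ\phi$. Then
$$U(y,x)=U_0(y+i|x|)=q\circ\Phi,\qquad \Phi=\mu(|\hat\phi|)^{1/2}\,\hat\phi,$$
is smooth, $\Phi$ is a homeomorphism, and the origin is the only critical point.

Fix $j$ and let $\hat A_j$ be the spherical shell with the radii of $A_j$. The potential is positive on the compact set $\hat A_j\cap[x=0]$. So there is $\rho_j>0$ such that the motions of small energy have $|x|\geq\rho_j$ while they are in $\hat A_j$. The angular momentum $J=|x\wedge\dot x|$ is conserved. Along such a piece of motion, $y+i|x|$ is a plane Newtonian motion, with the same energy $h$, for the potential
$$U_0+\frac{J^2}{2\rho^2}.$$
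Replace $\rho^{-2}$ by a fixed smooth function which agrees with it for $\rho\geq\rho_j$. By \eqref{rescaled} and Proposition \ref{barrier}, the motion does not cross $\hat A_j$ if $|h|$ and $J$ are small enough. Both tend to zero as the initial state tends to $(0,{\bf 0})$, and stability follows as before. \qed

\section{Proof of Theorem \ref{valley}}\label{valleys}

We keep the notation of subsection \ref{statements} and the integer $N$ of Theorem \ref{square_gate}.

\subsection{The block}

We extend the second gate to the box $B$, in such a way that near $\partial B$ the potential depends only on $t$.

Let $v_0=\max_QV_0=2u(5/4)$ and $v_1=v_0+2$. Let $\Theta$ be a smooth non decreasing function with $\Theta(v)=v$ for $v\leq v_0$ and $\Theta(v)=v_0+1$ for $v\geq v_0+1$. By convexity $u(2)\geq4u(5/4)\geq v_0+1$, so $\Theta(V_0)$ is constant outside $[-2,2]^2$. Let $\beta:\R\to[0,1]$ be smooth, equal to one on $[-4,4]$ and supported in $(-5,5)$. Given an $\alpha$-arc and $0<w\leq\alpha^N$, define on $B$ the smooth non negative function
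\begin{equation}\label{block}
F=v_1\,\chi(t/R)+\big(1-\chi(t/R)\big)\ \beta\big(s\exp(-6|t|)\big)\ \chi(t/w)\ \Theta(V_0).
\end{equation}
On $Q$ it equals $\chi(t/w)V_0$. It vanishes for $|t|\leq w$, and its second summand is supported in the interior of
$$B'=\{|s|\leq S,\ w/2\leq|t|\leq3R\}.$$

\begin{lema}\label{block_lemma}
If $\alpha$ is small enough, the following assertions hold.
\begin{enumerate}
\item Let $E\geq0$ be smooth on $B$, with $\|E\|_{C^m(Q)}\leq\alpha^N$. No Newtonian motion of $F+E$ in $B$, with energy in $[\lambda,1]$, joins the sides $s=S$ and $s=-S$.
\item There is a diffeomorphism $\psi$ of $B$, preserving $t$ and supported in the interior of $B'$, such that $t\,\partial_t(F\circ\psi)\geq0$. The inequality is strict for $R<|t|<2R$.
\end{enumerate}
\end{lema}
\begin{proof}
A motion joining the two sides has a piece in $[\,|s|\leq4\,]$ joining $s=4$ and $s=-4$. On this piece $1\geq F\geq\chi(t/w)\Theta(V_0)$, so it satisfies $|t|\leq2w$ whenever it is not in the interior of $Q$. Removing the interior of $Q$ from $\{|s|\leq4,\ |t|\leq2w\}$ leaves two components. One contains the end $s=4$ and meets $Q$ in its right side. The other contains the end $s=-4$ and meets $Q$ in its top side. So the motion joins the two doors inside $Q$, against Theorem \ref{square_gate}. This proves the first item.

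For the second, consider on $[t\neq0]$ the vector field $X=\sign(t)\,\partial_t+6s\,\partial_s$.

\medskip
\noindent\textbf{Claim:} \textit{$X(V_0)\geq0$ on $[-2,2]^2\cap[t\neq0]$.}
\medskip

This is clear on $[-1,1]^2$, so consider a point outside that square and put $a_1=u'(x)$, $a_2=u'(y)$. If the coordinates were exactly \eqref{rigid}, we would have
$$\sqrt2\,X(V_0)=\sign(t)\,(a_1+a_2)+3\sqrt2\,(x-y)(a_1-a_2).$$
The last term is non negative by convexity. If $x,y>1/2$ or $x,y<-1/2$, then $|t|>1/3$ and the first term equals $|a_1|+|a_2|$. Otherwise $|x-y|\geq1/2$ and $a_1a_2\leq0$, so the last term is at least $2(|a_1|+|a_2|)$ and the sign of $t$ is irrelevant. In all cases the sum is at least $|a_1|+|a_2|$. Passing to the actual normal coordinates does not change the sign of $t$ in the first case, and introduces an error $O(\alpha)(|a_1|+|a_2|)$. This proves the claim.

Hence $X(\Theta(V_0))\geq0$ on $B\cap[t\neq0]$. Since $X$ annihilates $s\exp(-6|t|)$, differentiating \eqref{block} gives
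$$X(F)=X\big(\chi(t/R)\big)\,\big(v_1-\beta\,\chi(t/w)\,\Theta(V_0)\big)+\big(1-\chi(t/R)\big)\,\beta\,X\big(\chi(t/w)\,\Theta(V_0)\big).$$
Both terms are non negative, and the first is positive for $R<|t|<2R$.

Let $\varphi^\sigma$ be the flow of a vector field on $\R$ which is supported in $(-S,S)$ and equals $6s\,\partial_s$ for $|s|\leq S-1$. Let $\sigma(t)$ be smooth, supported in $w/2<|t|<3R$ and equal to $|t|$ for $w\leq|t|\leq2R$. Define
$$\psi(s,t)=\big(\varphi^{\sigma(t)}(s),\,t\big).$$
Since $F$ does not depend on $s$ for $|s|\geq S-1$, we have $\sign(t)\,\partial_t(F\circ\psi)=X(F)\circ\psi$ for $w\leq|t|\leq2R$. For the other values of $t$ the function $F$ is locally constant. This proves the second item.
\end{proof}

\subsection{The placement of the blocks}

From now on $(s,t)$ are normal coordinates along $Z$ and $\kappa$ is the curvature of $Z$. The blocks of \textit{level} $j$ will stop the motions with energy in $[\lambda^{j+1},\lambda^j]$. Their scale and their width parameter will be
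$$\ell_j=j^{-4},\qquad w_j=j^{-6N}.$$
We only use levels $j\geq j_0$, where $j_0$ is large enough for the inequalities below. Two levels $i<j$ are \textit{close} if $i\geq\log j$. For $p\in Z$, let $J_{j,p}$ be the closed arc of $Z$ with center $p$ and length $2S\ell_j$.

\begin{lema}\label{placement}
There are finite sets $Z_j\subset Z$, $j\geq j_0$, such that:
\begin{enumerate}
\item $|\kappa|\geq1/j$ on $Z_j$.
\item Two different arcs $J_{j,p}$, $p\in Z_j$, are disjoint if their levels are equal or close.
\item The greatest length of a component of $Z-Z_j$ tends to zero as $j\to\infty$.
\end{enumerate}
\end{lema}
\begin{proof}
We construct the sets by induction, with at most $j$ points in $Z_j$. Distances are measured along $Z$. Let $Y_j$ be the set of points with $|\kappa|\geq1/j$ whose distance to $Z_i$ is greater than $2S\ell_i$ for every level $i<j$ close to $j$. Let $Z_j$ be a maximal subset of $Y_j$ with mutual distances at least $\mathrm{length}(Z)/j$. The first two items follow.

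The set excluded by the previous levels has length at most $\sum_{i\geq\log j}4S\,i^{-3}$, which tends to zero. Since $Z$ contains no segment, every open arc has a subarc on which $|\kappa|$ is bounded away from zero. Hence every open arc meets $Y_j$ for all large $j$. The third item follows from the maximality of $Z_j$ and the compactness of $Z$.
\end{proof}

Let $p\in Z_j$. On $J_{j,p}$ the curvature varies by $O(j^{-4})$, while $|\kappa(p)|\geq1/j$. Dilate the plane by $1/\ell_j$ and apply a rigid motion. With a suitable orientation, $J_{j,p}$ becomes an $\alpha$-arc with
$$\alpha=\tfrac23\,\ell_j\,|\kappa(p)|,\qquad j^{-6}\leq\alpha=O(j^{-4}).$$
In particular $w_j\leq\alpha^N$, and Lemma \ref{block_lemma} applies with $w=w_j$. Denote by $B_{j,p}$, $B'_{j,p}$, $Q_{j,p}$, $F_{j,p}$ and $\psi_{j,p}$ the objects of the previous subsection, carried back to the original plane by this similarity.

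Define
$$U_j=\begin{cases}\lambda^jF_{j,p}&\mbox{on }B_{j,p},\ p\in Z_j,\\ \lambda^j\,v_1\,\chi\big(\dist(\cdot,Z)/(R\ell_j)\big)&\mbox{elsewhere,}\end{cases}\qquad\qquad U=\sum_{j\geq j_0}U_j .$$
Each $U_j$ is smooth and non negative, and vanishes for $|t|\leq w_j\ell_j$. The rescaled arcs have uniformly bounded derivatives of every order, so \eqref{block} gives, for every $l$,
\begin{equation}\label{norms}
\|U_j\|_{C^l}\leq C_l\,\lambda^j\,(w_j\ell_j)^{-l}=C_l\,\lambda^j\,j^{(6N+4)l}.
\end{equation}
Hence $U$ is smooth. Since $U_j>0$ at distance greater than $R\ell_j$ from $Z$, the zero locus of $U$ is exactly $Z$.

\begin{lema}\label{disjoint}
The sets $B'_{j,p}$ are pairwise disjoint. Moreover, $U_i$ vanishes on $Q_{j,p}$ whenever $i\leq2j$ and $i\neq j$.
\end{lema}
\begin{proof}
Boxes of equal or close levels are disjoint by Lemma \ref{placement}. If $i<\log j$, then
$$3R\,\ell_j<\tfrac12(\log j)^{-6N-4}<\tfrac12\,w_i\ell_i ,$$
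so the boxes of level $j$ miss the sets $B'_{i,p'}$, and $U_i$ vanishes on them. This proves the first assertion, and the second for $i<\log j$.

Every other level $i\leq2j$, $i\neq j$, is close to $j$. Then $U_i=\lambda^iv_1\chi(t/(R\ell_i))$ on $B_{j,p}$. This vanishes on $Q_{j,p}$, where $|t|<4\ell_j<R\ell_j/16\leq R\ell_i$.
\end{proof}

\subsection{End of the proof}

Let $p\in Z_j$. In the rescaled box $B_{j,p}$ we have
$$\lambda^{-j}U=F+E,\qquad E=\lambda^{-j}\sum_{i\neq j}U_i\geq0 .$$
Rescaling does not increase the derivatives. So by Lemma \ref{disjoint} and \eqref{norms},
$$\|E\|_{C^m(Q)}\leq C_m\sum_{i>2j}\lambda^{i-j}\,i^{(6N+4)m}\leq j^{-6N}\leq\alpha^N .$$

Consider a motion of $U$ with energy in $[\lambda^{j+1},\lambda^j]$. It stays at distance less than $2R\ell_j$ from $Z$, because $U_j=\lambda^jv_1>\lambda^j$ elsewhere. After rescaling space and time, it is in each box of level $j$ a motion of $F+E$ with energy in $[\lambda,1]$. By the first item of Lemma \ref{block_lemma}, its coordinate $s$ cannot traverse any of the arcs $J_{j,p}$, $p\in Z_j$. By the third item of Lemma \ref{placement}, the diameter of the motion is bounded by a quantity which depends only on $j$ and tends to zero as $j\to\infty$.

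The intervals $[\lambda^{j+1},\lambda^j]$ cover all the small positive energies, and the motions of energy zero are constant. Since the speed at energy $h$ is at most $\sqrt{2h}$, the first item of Theorem \ref{valley} is proved.

For the second, let $\Psi$ be equal to $\psi_{j,p}$ on each $B'_{j,p}$ and to the identity elsewhere. These sets are disjoint, they form a locally finite family off $Z$, and their diameters tend to zero. So $\Psi$ is a homeomorphism of the plane which fixes $Z$ pointwise, preserves $t$ and is a diffeomorphism off $Z$.

Outside the sets $B'_{j,p}$ of its own level, $U_j$ depends only on $t$. Hence $U_j\circ\Psi$ equals $\lambda^jF_{j,p}\circ\psi_{j,p}$ on $B_{j,p}$, and equals $U_j$ outside these boxes. By the second item of Lemma \ref{block_lemma}, $t\,\partial_t(U_j\circ\Psi)\geq0$, with strict inequality for $R\ell_j<|t|<2R\ell_j$. Consecutive intervals of this form overlap. Therefore
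$$t\,\partial_t(U\circ\Psi)>0\qquad\mbox{for}\quad 0<|t|<2R\ell_{j_0}.$$
It follows that
$$\Xi(s,t)=\Big(s,\ \sign(t)\,\sqrt{U(\Psi(s,t))}\Big)$$
is a homeomorphism between neighbourhoods of $Z$ which fixes $Z$ pointwise and is a diffeomorphism off $Z$. The map $\Phi=\Xi\circ\Psi^{-1}$ has the same properties and satisfies $U=\dist(\cdot,Z)^2\circ\Phi$. This proves Theorem \ref{valley}. \qed

\begin{thebibliography}{BMP}

\bibitem[Ar]{Ar}
V. I. Arnold, \emph{Arnold's Problems}, Springer-Verlag (2004).

\bibitem[BB]{BB}
M. L. Bertotti, S. V. Bolotin, \emph{On the influence of the kinetic energy on the stability of equilibria of natural Lagrangian systems}, Arch. Rational Mech. Anal., {\bf 152} (2000), 65--79.

\bibitem[Br]{Br}
M. Brunella, \emph{Instability of equilibria in dimension three}, Ann. Inst. Fourier, {\bf 48} (1998), 1345--1357.

\bibitem[Bun]{Bun}
L. A. Bunimovich, \emph{Mushrooms and other billiards with divided phase space}, Chaos, {\bf 11} (2001), 802--808.

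\bibitem[BMP]{BMP}
J. M. Burgos, E. Maderna, M. Paternain, \emph{On the Lyapunov instability in Newtonian dynamics}, Nonlinearity, {\bf 34} (2021), 6719--6726.

\bibitem[BP]{BP}
J. M. Burgos, M. Paternain, \emph{On the Lagrange\,-\,Dirichlet converse in dimension three}, arXiv:2208.01139.

\bibitem[Di]{Di}
L. G. Dirichlet, \emph{\"Uber die Stabilit\"at des Gleichgewichts}, J. Reine Angew. Math., {\bf 32} (1846), 85--88.

\bibitem[EP]{EP}
A. Enciso, D. Peralta-Salas, \emph{Stability and instability for particle dynamics in magnetic fields}, arXiv:2610.27893.

\bibitem[Ha]{Ha}
P. Hagedorn, \emph{Die Umkehrung der Stabilit\"atss\"atze von Lagrange\,-\,Dirichlet und Routh}, Arch. Rational Mech. Anal., {\bf 42} (1971), 281--316.

\bibitem[Hi]{Hi}
M. W. Hirsch, \emph{Differential Topology}, Graduate Texts in Mathematics {\bf 33}, Springer (1976).

\bibitem[Ko]{Ko}
V. V. Kozlov, \emph{Instability of equilibrium in a potential field}, Russian Math. Surveys, {\bf 36} (1981), 238--239.

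\bibitem[KT]{KT}
V. V. Kozlov, D. V. Treshchev, \emph{Instability of isolated equilibria of dynamical systems with invariant measure in spaces of odd dimension}, Math. Notes, {\bf 65} (1999), 565--570.

\bibitem[La]{La}
M. Laloy, \emph{On equilibrium instability for conservative and partially dissipative systems}, Internat. J. Non-Linear Mech., {\bf 11} (1976), 295--301.

\bibitem[LP]{LP}
M. Laloy, K. Peiffer, \emph{On the instability of equilibrium when the potential has a non-strict local minimum}, Arch. Rational Mech. Anal., {\bf 78} (1982), 213--222.

\bibitem[Ly]{Ly}
A. M. Lyapunov, \emph{Probl\`eme g\'en\'eral de la stabilit\'e du mouvement}, Ann. of Math. Studies {\bf 17}, Princeton University Press (1947).

\bibitem[Mo]{Mo}
J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem[Or]{Or}
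R. Ortega, \emph{Asymmetric oscillators and twist mappings}, J. London Math. Soc., {\bf 53} (1996), 325--342.

\bibitem[Pa1]{Pa1}
V. P. Palamodov, \emph{Stability of equilibrium in a potential field}, Functional Anal. Appl., {\bf 11} (1977), 277--289.

\bibitem[Pa2]{Pa2}
V. P. Palamodov, \emph{Stability of motion and algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2, {\bf 168} (1995), 5--20.

\bibitem[PP]{PP}
L. Penrose, R. Penrose, \emph{Puzzles for Christmas}, New Scientist, 25 December 1958.

\bibitem[Pr]{Pr}
A. O. Prishlyak, \emph{Topological equivalence of smooth functions with isolated critical points on a closed surface}, Topology Appl., {\bf 119} (2002), 257--267.

\bibitem[Ta]{Ta}
S. D. Taliaferro, \emph{Stability for two dimensional analytic potentials}, J. Differential Equations, {\bf 35} (1980), 248--265.

\bibitem[Ur]{Ur}
A. J. Ure\~na, \emph{To what extent are unstable the maxima of the potential?}, Ann. Mat. Pura Appl., {\bf 199} (2020), 1763--1775.

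\bibitem[Wh]{Wh}
H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc., {\bf 36} (1934), 63--89.

\bibitem[Wi]{Wi}
A. Wintner, \emph{The Analytical Foundations of Celestial Mechanics}, Princeton University Press (1941).

\bibitem[Yu]{Yu}
X. Yuan, \emph{Zero-energy asymptotic motions and Arnold's instability problem}, arXiv:2611.19880.

\end{thebibliography}
\end{document}
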